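\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{cons}[prop]{Construction}

\def\bF{{\mathbb F}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\Br{\mathrm{Br}}
\def\Pic{\mathrm{Pic}}
\def\Sym{\mathrm{Sym}}
\def\Frob{\mathrm{Frob}}
\def\sgn{\mathrm{sgn}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{The fibration method over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
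Let $K$ be a global function field with constant field $\mathbb F_q$. We prove the conjecture of Harpaz and Wittenberg on locally split values of separable polynomials over $K$ when $q$ is large in terms of the degrees of the field extensions involved. This gives a fibration theorem for rational points with no restriction on the number of non-split fibers or on the Galois groups which split them. The main tool is a vanishing theorem for the twisted cohomology of spaces of sections of a ruled surface, valid in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CTS82} Colliot-Th\'el\`ene and Sansuc showed that Schinzel's Hypothesis can be used to find rational points on pencils of conics. Their argument grew into the fibration method. Its goal is to show that if the rational points on the fibers of a morphism $X \to \bP^1$ are dense in the Brauer--Manin set, then the same is true of $X$. Harpaz and Wittenberg reduced this problem over number fields to a conjecture on the prime factors of polynomial values (\cite[Conjecture 9.1]{HW16}). That conjecture involves non-abelian splitting conditions, and it is not known to follow from Schinzel's Hypothesis. In this paper we prove it, together with the resulting fibration theorem, over global function fields with a large constant field.

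Let $K$ be the function field of a smooth projective geometrically connected curve $C$ over a finite field $\bF_q$ of characteristic $p$. Rational points of $\bP^1_K$ are sections of the ruled surface $C \times \bP^1$, and the bad fibers of a fibration define a curve in this surface. We study the way in which a section of large height meets this curve.

\subsection{Main results}
By a fibration we mean a surjective morphism $\phi: X \to \bP^1_K$ from a smooth projective geometrically integral variety whose generic fiber is smooth and geometrically integral. A fiber is split if it has a geometrically integral open subscheme. A closed point of $\bP^1_K$ is separable if its residue field is separable over $K$. A Hilbert subset of $\bP^1(K)$ is the set of rational points over which a given connected finite \'etale Galois cover of a dense open subset of $\bP^1_K$ has a connected fiber.

\begin{defi} \label{defi:datum}
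A splitting datum for $\phi$ consists of
\begin{enumerate}
\item separable closed points $m_1,\ldots,m_n$ of $\bP^1_K$, $n \geq 1$, away from which all fibers are split;
\item an irreducible component $X_i$ of each $\phi^{-1}(m_i)$ along which $\phi$ is generically smooth;
\item a finite subgroup $B \subset \Br(X \setminus \bigcup_i \phi^{-1}(m_i))$ of order prime to $p$.
\end{enumerate}
Let $k_i$ be the residue field of $m_i$. The residues of $B$ along $X_i$ define a finite abelian extension $E_i$ of the function field of $X_i$. Let $M_i$ be the Galois closure over $k_i$ of the algebraic closure of $k_i$ in $E_i$. The degree of the datum is $\sum_i [M_i:K]$.
\end{defi}

\begin{theo} \label{theo:fibration}
For every integer $R$ there is a constant $q_0(R)$ with the following property. Suppose that $q \geq q_0(R)$ and that $\phi: X \to \bP^1_K$ has a splitting datum of degree $\leq R$. Let $H \subset \bP^1(K)$ be a Hilbert subset. Then every point of $X(\mathbf A_K)^{\Br}$ is a limit of adelic points which lie in smooth fibers $X_t$ with $t \in H$ and are orthogonal to $B$.
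\end{theo}

The constant $q_0(R)$ does not depend on $p$, on the genus of $C$, on the ramification of the $M_i$, or on the quality of the approximation. Taking $B = 0$ we obtain:

\begin{coro} \label{coro:hasse}
In the situation of Theorem \ref{theo:fibration}, suppose that the smooth fibers over $H$ satisfy the Hasse principle and weak approximation. Then $X(K)$ is dense in $X(\mathbf A_K)^{\Br}$.
\end{coro}

\begin{rema} \label{rema:section}
If the generic fiber is separably rationally connected, then $\phi$ has a section over $\overline K$ by \cite{dJS03}. Since $X$ is smooth this section lies in the smooth locus of $\phi$, so components $X_i$ always exist. Thus Corollary \ref{coro:hasse} applies to pencils of quadrics, of Severi--Brauer varieties, and of del Pezzo surfaces of degree $\geq 5$ whose non-split fibers lie over separable points.
\end{rema}

The group $B$ lets us treat fibers which have a Brauer--Manin obstruction of their own.

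\begin{theo} \label{theo:rational}
Let $\phi: X \to \bP^1_K$ be a fibration whose singular fibers lie over separable points. Suppose that over a separable closure of $K(t)$ the generic fiber is rational, and that the Galois group acts on its Picard group through a group of order prime to $p$. Then the following holds for every constant field extension $K'/K$ of sufficiently large degree. If $X_t(K')$ is dense in $X_t(\mathbf A_{K'})^{\Br}$ for every smooth fiber over a $K'$-point, then $X(K')$ is dense in $X(\mathbf A_{K'})^{\Br}$.
\end{theo}

\subsection{Split values of polynomials}
Let $P_1,\ldots,P_n \in K[t]$ be distinct monic irreducible separable polynomials. We put $P = \prod P_i$ and $k_i = K[t]/(P_i)$, and we let $a_i \in k_i$ be the class of $t$. The next statement is \cite[Conjecture 9.1]{HW16} for $K$.

\begin{theo} \label{theo:hw}
Let $L_i/k_i$ be finite separable extensions and let $b_i \in k_i^*$. Assume that $q$ is larger than a constant depending only on $\sum [L_i:K]$. Let $S$ be a finite set of places of $K$ outside of which every $L_i/k_i$ is unramified and every $b_i$ is a unit. For $v \in S$ let $t_v \in K_v$ be such that $(t_v - a_i)/b_i$ is a norm from $(L_i \otimes_K K_v)^*$ for all $i$. Then there is a $t \in K$, arbitrarily close to the $t_v$, such that $L_i$ has a place of degree $1$ over every place $w$ of $k_i$ which does not lie above $S$ and satisfies $w(t-a_i) > 0$.
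\end{theo}

Both Theorem \ref{theo:fibration} and Theorem \ref{theo:hw} come from a common refinement of the homogeneous Schinzel Hypothesis and the Chebotarev density theorem. Let $M_i/k_i$ be finite Galois extensions with groups $G_i$. We call a finite set of places $S$ admissible if outside of $S$ the polynomial $P$ is integral with unit discriminant and the $M_i/K$ are unramified. We write $\rec_w: k_{i,w}^* \to G_i^{\mathrm{ab}}$ for the local reciprocity map.

\begin{theo} \label{theo:primes}
For every integer $R$ there is a constant $q_0(R)$ with the following property. Suppose that $\sum [M_i:K] \leq R$ and $q \geq q_0(R)$. Let $S$ be admissible, and for $v \in S$ let $t_v \in K_v$ satisfy $P(t_v) \neq 0$. Let $\sigma_i \in G_i$ be elements such that
\begin{equation} \label{eq:reciprocity}
\sigma_i \cdot \prod_{v \in S} \prod_{w | v} \rec_w(t_v - a_i) = 1 \quad \text{in } G_i^{\mathrm{ab}}.
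\end{equation}
Then there is a $t \in K$, arbitrarily close to the $t_v$, such that for each $i$ exactly one place $w_i$ of $k_i$ not above $S$ satisfies $w_i(t-a_i) > 0$. Moreover $w_i(t-a_i) = 1$ and $\Frob_{w_i}$ is conjugate to $\sigma_i$.
\end{theo}

\begin{rema}
Our argument says nothing about $q < q_0(R)$, and it does not treat non-split fibers over inseparable points. The constant $q_0(R)$ is effective, but we have not tried to make it small.
\end{rema}

To prove Theorem \ref{theo:primes} we count points on spaces of sections, weighted by the traces of local systems built from the intersection points with a fixed curve. Theorem \ref{theo:vanishing} shows that for most of these local systems the top cohomology groups vanish, in a range which is linear in the height. Its proof is an induction in which two of the intersection points collide. The boundary of this degeneration is a union of spaces of sections of the same kind, with some additional jets prescribed.

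\subsection{Comparison to previous works}
Over number fields the fibration method is known to work in the following situations, among others:
\begin{itemize}
\item the non-split fibers lie over a locus of degree at most $2$, or of degree $3$ under extra hypotheses (\cite{Har94}, \cite{HW16}, \cite{HWW22});
\item the ground field is $\bQ$ and the non-split fibers lie over rational points (\cite{BMS14}, \cite{Mat18}, \cite{HW16});
\item the fibers are split by abelian extensions and one assumes Schinzel's Hypothesis (\cite{CTS82}, \cite{CTSSD98}).
\end{itemize}
Over global function fields there are general results for zero-cycles (\cite{TX26}), and there are counting results for rational points on certain quartic del Pezzo surfaces (\cite{DLTT25}, \cite{Tan26}).

Prime values of polynomials are well understood when the height is fixed and $q \to \infty$ (\cite{BS12}, \cite{Ent16}, and \cite{BGKS20} for Frobenius conditions). Such results do not give approximation theorems over a fixed field. For fixed large $q$, Sawin and Shusterman proved the Bateman--Horn conjecture for quadratic polynomials (\cite{SS22}). To the best of our knowledge the following features of this paper are new:
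\begin{itemize}
\item The field is fixed, while the polynomials have arbitrary degree and the splitting conditions are non-abelian.
\item We allow wild ramification and characteristic $2$.
\end{itemize}

Several of our techniques come from earlier work. The translation of factorization statistics into twisted cohomology follows \cite{CEF14} and \cite{Saw21}, and the latter also uses vanishing cycles. The local models in Lemma \ref{lemm:local} are adapted from Drinfeld's proof of the Grinberg--Kazhdan theorem (\cite{Dri02}). We bound Betti numbers by the method of \cite{Kat01}. Section \ref{sect:fibration} follows the strategy of \cite{Har94} and \cite{HW16}.

\section{Preliminaries}

We fix a prime $\ell \neq p$ and an isomorphism $\overline{\bQ}_\ell \cong \mathbb C$. Sheaves and representations have coefficients in $\overline{\bQ}_\ell$ unless otherwise specified. We write $g$ for the genus of $C$.

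\subsection{Nearby cycles} \label{subsec:nearby}
Let $T$ be the spectrum of a strictly henselian discrete valuation ring containing an algebraically closed field $k$. The nearby cycle functor $R\Psi$ commutes with proper pushforward, with smooth pullback, and with tensoring by a lisse sheaf. We need two further properties from \cite[Section 4]{Ill94}.
\begin{enumerate}
\item If $\mathcal F$ is a constructible sheaf on a $T$-scheme of finite type whose generic fiber has dimension $D$, then $R^u\Psi \mathcal F$ has support of dimension $\leq D-u$.
\item If $\mathcal G$ is a constructible sheaf on a $k$-scheme of finite type, then $R\Psi(\mathcal G \boxtimes \mathcal F) = \mathcal G \boxtimes R\Psi \mathcal F$.
\end{enumerate}
For $u,\kappa \geq 0$ we have
\begin{equation} \label{eq:numerical}
u + 2(D - \max\{u,\kappa\}) \leq 2D - \kappa.
\end{equation}
Thus (1) shows that $H^i_c(Z,R\Psi\mathcal F) = 0$ for $i > 2D-\kappa$ whenever $Z$ is a locally closed subset of the special fiber of dimension $\leq D-\kappa$.

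\subsection{Representations of wreath products}
Let $(G_c)$ be a finite collection of finite groups, let $N = (N_c)$ be non-negative integers, and put $W_N = \prod_c G_c \wr \mathfrak S_{N_c}$. This group permutes $N_c$ letters of each type $c$. A reflection is an element of $W_N$ conjugate to a transposition. Its support is the pair of letters that it exchanges.

\begin{defi}
A representation of $W_N$ has depth $\geq m$ if it is spanned by vectors each of which is negated by $m$ reflections with pairwise disjoint supports.
\end{defi}

\begin{lemm} \label{lemm:depth}
Suppose that $V$ has depth $\geq m$.
\begin{enumerate}
\item Every direct summand of $V$ has depth $\geq m$. The restriction of $V$ to the subgroup $W_{N'}$ obtained by omitting $n$ letters has depth $\geq m-n$.
\item Suppose $m \geq 1$, and let $N(c)$ be obtained by omitting two letters of type $c$. Then $V$ is a direct summand of $\bigoplus_c \mathrm{Ind}_{\mathfrak S_2 \times W_{N(c)}}^{W_N} (\sgn \boxtimes V_c')$, where each $V'_c$ has depth $\geq m-1$.
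\end{enumerate}
\end{lemm}

\begin{proof}
A summand is a quotient, and at most $n$ of the $m$ supports contain an omitted letter. This proves (1). For (2), let $V'_c$ be the span of the vectors which are negated by the transposition of the two omitted letters and by $m-1$ reflections in $W_{N(c)}$ with disjoint supports. The translates of the $V'_c$ span $V$.
\end{proof}

\begin{lemm} \label{lemm:criterion}
Let $V$ be a representation of $W_N$. Let $v$ lie in the isotypic component of an irreducible representation $\boxtimes_x \theta_x$ of $\prod_c G_c^{N_c}$, where $x$ runs over the letters. Suppose there are $m$ disjoint pairs $\{x,y\}$ of letters of the same type for which $\theta_x$ and $\theta_y$ are not one and the same $1$-dimensional character. Then $v$ is a sum of vectors negated by $m$ reflections with disjoint supports.
\end{lemm}

\begin{proof}
Let $K_j$ be the group generated by the reflections supported on the $j$th pair $\{x,y\}$. It contains the elements $(h,h^{-1})$ of $G_c \times G_c$. The group that these generate contains $[G_c,G_c] \times 1$ and $1 \times [G_c,G_c]$, so it has no invariants in $\theta_x \boxtimes \theta_y$. Hence $v$ is killed by the averaging operator of each $K_j$, and $v$ lies in a sum of representations $\boxtimes_j \tau_j$ of $\prod K_j$ with every $\tau_j$ irreducible and nontrivial. Finally, the $(-1)$-eigenvectors of the reflections in $K_j$ span a nonzero subrepresentation of $\tau_j$, so they span $\tau_j$.
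\end{proof}

\section{Families of sections} \label{sect:families}

In this section and the next we work over an algebraically closed field $k$ of characteristic $p$. We fix the following data:
\begin{itemize}
\item a non-empty finite set $S \subset C$ with complement $C^\circ$;
\item a smooth projective curve $\Gamma$ with connected components $\Gamma_c$, and a finite morphism $\pi: \Gamma \to C$ of degree $r \geq 2$ which is \'etale over $C^\circ$;
\item a regular function $a$ on $\Gamma^\circ = \pi^{-1}(C^\circ)$ which separates the points of each fiber of $\pi$;
\item for each $c$, a connected finite \'etale Galois cover $Y_c \to \Gamma_c \cap \Gamma^\circ$ with group $G_c$.
\end{itemize}
Let $\mathcal L$ be a line bundle of degree $d$ on $C$ and put $E = H^0(C,\mathcal L^{\oplus 2})$. For $s = (\lambda,\mu) \in E$ we regard $f_s = \lambda - a\mu$ as a section of $\pi^*\mathcal L \otimes a^*\mathcal O_{\bP^1}(1)$. We let $F_s$ be the norm of $f_s$, so that $\dv F_s = \pi_* \dv f_s$ when $F_s \neq 0$. For an effective divisor $Z$ on $C$, the restriction $s|_Z$ determines $F_s|_Z$ and $f_s|_{\pi^*Z}$. By Riemann--Roch, $s|_Z$ can be prescribed arbitrarily if $\deg Z \leq d-2g+1$.

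\subsection{Multiple zeros}
For a finite set $\Sigma \supset S$, let $n_\Sigma(s)$ be the sum of $\ord_x F_s$ over the points $x$ which either lie in $\Sigma$ or are multiple zeros of $F_s$. We put $n_\Sigma(s) = \infty$ if $F_s = 0$. The function $n_\Sigma$ is upper semicontinuous, since simple zeros outside of $\Sigma$ persist under deformation.

\begin{lemm} \label{lemm:codim}
For any integer $1 \leq w \leq d-2g+1$, the locus $\{n_\Sigma \geq rw\}$ has codimension at least $(w-1)/2$ in $E$.
\end{lemm}

\begin{proof}
Let $\gamma \in \Gamma$ lie over $x$ with ramification index $\epsilon$. We call $\ord_\gamma f_s > \epsilon(e-1)$ a condition of weight $e$ at $x$. It is a linear condition on $s|_{ex}$. Its codimension is at least $e$, as one sees by restricting to the multiples of a local section $s_0$ with $f_{s_0}(\gamma) \neq 0$. We also regard $s(x) = 0$ as a condition of weight $2$.

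At any point $x$ the section $s$ satisfies a condition of weight $\geq (\ord_x F_s)/r$. If $x \in C^\circ$ is a multiple zero of $F_s$ we can take this weight to be $\geq 2$. Indeed, either $f_s$ has a multiple zero over $x$, or it vanishes at two points over $x$ and then $s(x) = 0$. Suppose that $n_\Sigma(s) \geq rw$. After discarding some conditions and lowering one weight, we find that $s$ satisfies conditions at distinct points, of total weight $w' \in \{w-1,w\}$, with weight $\geq 2$ at each point outside of $\Sigma$. These cut out a subspace of codimension $\geq w'$ by Riemann--Roch. They move in a family of dimension $\leq w'/2$, and the claim follows.
\end{proof}

\subsection{Cells}

\begin{defi}
A cell is a pair $(Z,j)$ where $Z$ is an effective divisor of degree $\leq d-2g+1$ whose support $\Sigma$ contains $S$, and $j \in H^0(Z,\mathcal L^{\oplus 2})$ is such that $\ord_x F_s < \mathrm{mult}_x Z$ whenever $s|_Z = j$ and $x \in \Sigma$. We put
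\begin{equation*}
A(Z,j) = \{ s \in E \mid s|_Z = j \}
\end{equation*}
and let $U(Z,j) \subset A(Z,j)$ be the open subset where $F_s$ has no multiple zeros outside of $\Sigma$.
\end{defi}

The order of $f_s$ at each point of $\pi^{-1}(\Sigma)$ is constant on $A(Z,j)$. We call the other zeros of $f_s$ the roots of $s$. The number $N_c$ of roots on $\Gamma_c$ is constant. Over $U(Z,j)$ the roots form a finite \'etale scheme, and they map bijectively to the zeros of $F_s$ outside of $\Sigma$. By ordering the roots on each $\Gamma_c$ and lifting each of them to $Y_c$ we obtain a $W_N$-torsor over $U(Z,j)$. Thus every representation $V$ of $W_N$ defines a lisse sheaf on $U(Z,j)$, which we denote by $\mathcal V$.

\section{Colliding roots}

The goal of this section is to prove the following vanishing theorem.

\begin{theo} \label{theo:vanishing}
Suppose that $d \geq 8g+8$. Let $m \geq 0$ and let $(Z,j)$ be a cell with
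\begin{equation} \label{eq:budget}
\deg Z + 8rm \leq \frac{d}{16r}.
\end{equation}
If $V$ has depth $\geq 3rm$, then $H^i_c(U(Z,j),\mathcal V) = 0$ for all $i > 2\dim A(Z,j) - m$.
\end{theo}

We first describe the degeneration used in the inductive step.

\begin{cons} \label{cons:collision}
Let $(Z,j)$ be a cell with $\deg Z \leq d/32$, where $d \geq 8g+8$, and put $D = \dim A(Z,j) - 2$. Fix a type $c$ and a representation $V'$ of $W_{N(c)}$. Let $T$ be the strict henselization of the smooth surface $\Sym^2 Y_c$ at the generic point of the diagonal. The universal divisor pushes forward to relative divisors $\Theta$ on $\Gamma_T$ and $\Theta_C$ on $C_T$. Their geometric special fibers are $2\gamma$ and $2b$, where $b = \pi(\gamma) \notin \Sigma$.

Consider the sections $s$ such that $f_s|_\Theta = 0$ and $s|_Z = \xi(s) j$ for a scalar $\xi(s)$. They form a vector bundle $\mathcal E$ over $T$, whose projectivization $\mathcal P$ has relative dimension $D$. We identify $\{\xi \neq 0\} \subset \mathcal P$ with $\{\xi = 1\} \subset \mathcal E$. Let $\iota: \mathcal U \to \mathcal P$ be the open subset where $\xi \neq 0$ and where $\dv F_s - \Theta_C$ is reduced outside of $\Sigma$ and disjoint from $\Theta_C$. The roots other than $\Theta$ define a lisse sheaf $\mathcal V'$ on $\mathcal U$. On the geometric special fiber $\mathcal P_0$ we put
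\begin{equation*}
\Psi = R\Psi(\iota_! \mathcal V').
\end{equation*}
Finally, let $\mathcal S_n \subset \mathcal P_0$ be the locus where $\xi \neq 0$, $\ord_b F_s = n$, and $F_s$ has no multiple zeros outside of $\Sigma \cup \{b\}$. It is open in $\{\ord_b F_s = n\}$, and $\mathcal S_2$ is the special fiber $\mathcal U_0$.
\end{cons}

\begin{lemm} \label{lemm:local}
Let $s_0 \in \mathcal P_0$ satisfy $n_{\Sigma \cup \{b\}}(s_0) < d/4$, and put $n = \ord_b F_{s_0}$.
\begin{enumerate}
\item If $s_0 \notin \mathcal S_n$, then the stalk of $\Psi$ at $s_0$ is zero.
\item Suppose that $s_0 \in \mathcal S_n$. Put $Z' = Z + (2n+2)b$ and $j' = s_0|_{Z'}$. Then on $U(Z',j') \subset \mathcal S_n$ each cohomology sheaf of $\Psi$ is a direct sum of lisse sheaves, each defined by a summand of the restriction of $V'$ to a subgroup omitting $n-2$ letters.
\end{enumerate}
\end{lemm}

\begin{proof}
We separate the behavior near $b$ from the behavior elsewhere. Put $n_1 = n_{\Sigma \cup \{b\}}(s_0) - n$. Let $\mathcal T_1$ be the $k$-scheme of pairs $(Q,\bar s)$, with $Q \in \Sym^{n_1} C$ and $\bar s \in H^0(2Q+Z,\mathcal L^{\oplus 2})$, such that $\bar s|_Z$ is a multiple of $j$ and the zero scheme of $F_{\bar s}$ in $2Q$ is $Q$. Let $\mathcal T_2$ be the $T$-scheme of pairs $(Q,\bar s)$, with $Q \in \Sym^n C$ and $\bar s \in H^0(2Q+\Theta_C,\mathcal L^{\oplus 2})$, such that $f_{\bar s}|_\Theta = 0$ and the zero scheme of $F_{\bar s}$ in $2Q$ is $Q$.

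Let $\widetilde{\mathcal E}$ be the scheme of triples $(s,Q_1,Q_2)$ where $s \in \mathcal E$ satisfies $F_s \neq 0$, the divisors $Q_1+Z$ and $Q_2+\Theta_C$ are disjoint, and $(Q_i,s)$ defines a point of $\mathcal T_i$. By Nakayama's lemma the condition on $Q_i$ says that it is an open and closed subscheme of $\dv F_s$. Thus $\widetilde{\mathcal E} \to \mathcal E$ is \'etale. On the other hand
\begin{equation*}
2(n_1+n) + \deg Z + 2 \leq d-2g+1,
\end{equation*}
so $\widetilde{\mathcal E}$ is open in an affine bundle over an open subset of $\mathcal T_1 \times_k \mathcal T_2$. We shrink $\widetilde{\mathcal E}$ by requiring that $\dv F_s - Q_1 - Q_2$ be reduced and disjoint from $\Sigma$ and $\Theta_C$, and we replace each $\mathcal T_i$ by the open image of $\widetilde{\mathcal E}$. We then have smooth morphisms
\begin{equation*}
\mathcal P \longleftarrow \widetilde{\mathcal E} \longrightarrow \mathcal T_1 \times_k \mathcal T_2.
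\end{equation*}
The point $s_0$ lifts to $\widetilde{\mathcal E}$: take $Q_2 = nb$, and let $Q_1$ consist of the remaining zeros counted by $n_{\Sigma \cup \{b\}}(s_0)$.

Let $\iota_1: \mathcal T_1^\circ \to \mathcal T_1$ be the open subset where $\xi \neq 0$ and $Q$ is reduced outside of $\Sigma$. Let $\iota_2: \mathcal T_2^\circ \to \mathcal T_2$ be the open subset where $Q - \Theta_C$ is reduced and disjoint from $\Theta_C$. Then $\mathcal U$ and $\mathcal T_1^\circ \times \mathcal T_2^\circ$ have the same preimage in $\widetilde{\mathcal E}$. On this preimage the roots other than $\Theta$ fall into three groups. Those over $Q_i$ are cut out by $f_{\bar s}$ in $\pi^*Q_i$, so they are pulled back from $\mathcal T_i^\circ$. The others form a finite \'etale scheme over all of $\widetilde{\mathcal E}$ which maps to $\Gamma^\circ$. Restrict $V'$ to the corresponding product of three wreath products and write it as $\bigoplus V_1 \boxtimes V_2 \boxtimes V_3$. The pullback of $\iota_!\mathcal V'$ is $\bigoplus (\iota_{1!}\mathcal V_1 \boxtimes \iota_{2!}\mathcal V_2) \otimes \mathcal V_3$, where $\mathcal V_3$ is lisse on $\widetilde{\mathcal E}$. By Section \ref{subsec:nearby} the pullback of $\Psi$ is
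\begin{equation} \label{eq:product}
\bigoplus \left( \iota_{1!}\mathcal V_1 \boxtimes R\Psi(\iota_{2!}\mathcal V_2) \right) \otimes \mathcal V_3.
\end{equation}

If $s_0 \notin \mathcal S_n$, then its image in $\mathcal T_1$ is not in $\mathcal T_1^\circ$. This proves (1). In case (2) all of $U(Z',j')$ lifts to $\widetilde{\mathcal E}$, with $Q_2 = nb$ and with $Q_1$ the part of $\dv F_s$ supported on $\Sigma$. Its image in $\mathcal T_1$ lies in $\mathcal T_1^\circ$, and the first group of roots is empty. Its image in $\mathcal T_2$ is a single point. Thus the first two factors in \eqref{eq:product} are constant on $U(Z',j')$, proving (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:vanishing}:]
We argue by induction on $m$, for all algebraically closed fields $k$ at once. The case $m = 0$ is clear. Assume that the theorem holds up to $m$, and that $(Z,j)$ and $V$ satisfy the hypotheses for $m+1$. Put $U = U(Z,j)$ and $D = \dim A(Z,j) - 2$. We must show that $H^{2D+4-m}_c(U,\mathcal V) = 0$.

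\textbf{Step 1: marking two roots.}
Fix a type $c$. Let $\Omega \subset \Sym^2 Y_c$ be the open set of pairs with distinct images in $C \setminus \Sigma$. Let $U' \to U$ be the finite \'etale cover parametrizing $s \in U$ together with a pair in $\Omega$ lying over two roots of $s$, and let $h: U' \to \Omega$ be the projection. By Lemma \ref{lemm:depth} (2) it suffices to prove that
\begin{equation} \label{eq:goal}
H^{2D+4-m}_c(U', h^*\sgn \otimes \mathcal V') = 0
\end{equation}
whenever $V'$ has depth $\geq 3r(m+1)-1$.

Consider a fiber of $h$, and let $b_1,b_2 \in C$ be the images of the marked points. On this fiber the jet $s|_{2b_1+2b_2}$ varies in a set of dimension $\leq 6$. Fixing this jet gives the open part of a cell with divisor $Z + 2b_1 + 2b_2$ and dimension $D-6$, to which the induction hypothesis for $m$ applies. Hence $R^ih_!\mathcal V' = 0$ for $i > 2D-m$. The group in \eqref{eq:goal} is therefore $H^4_c(\Omega,\sgn \otimes R^{2D-m}h_!\mathcal V')$. Up to a Tate twist this is the space of Galois coinvariants of the generic stalk.

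The inertia group of the diagonal in $\Sym^2 Y_c$ acts nontrivially on $\sgn$. This holds in every characteristic, because the involution of $Y_c \times Y_c$ fixes the diagonal pointwise. So it is enough to show that this inertia group acts trivially on the generic stalk of $R^{2D-m}h_!\mathcal V'$. In the notation of Construction \ref{cons:collision} this stalk is the middle term of the exact sequence
\begin{equation*}
H^{2D-m}_c(\mathcal U_0,\Psi) \to H^{2D-m}(\mathcal P_0,\Psi) \to H^{2D-m}(\mathcal P_0 \setminus \mathcal U_0,\Psi).
\end{equation*}
Since $\mathcal U$ is smooth over $T$ and $\mathcal V'$ is lisse on it, inertia acts trivially on the first term. It remains to show that the last term vanishes.

\textbf{Step 2: sections with many multiple zeros.}
By Lemma \ref{lemm:codim} the closed set $\{n_{\Sigma \cup \{b\}} \geq d/4\}$ has codimension $\geq d/(8r) - 1$ in $E$. By \eqref{eq:budget} its codimension in $\mathcal P_0$ is at least
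\begin{equation*}
\frac{d}{8r} - 2\deg Z - 2 \geq 16r(m+1) - 2 \geq m+1.
\end{equation*}
By Section \ref{subsec:nearby} this set contributes nothing in degree $2D-m$.

\textbf{Step 3: the other boundary strata.}
We stratify the rest of $\mathcal P_0 \setminus \mathcal U_0$ by $\ord_b F_s$. By Lemma \ref{lemm:local} (1) it suffices to show that $H^{2D-m}_c(\mathcal S_n,\Psi) = 0$ for those $n \geq 3$ for which the constant value of $n_{\Sigma \cup \{b\}}$ on $\mathcal S_n$ is less than $d/4$.

A general point of $\mathcal P_0$ satisfies $\ord_b F_s = 2$, while on $\mathcal S_n$ the section $f_s$ vanishes to order $\geq n/r$ at some point over $b$. Thus the codimension of $\mathcal S_n$ is at least $\kappa = \max\{1, \lceil n/r \rceil - 2\}$. If $\kappa > m$ we are done by Section \ref{subsec:nearby}. Otherwise put $m' = m+1-\kappa \leq m$. We have $n \leq 3r\kappa$ and so $2n+2 \leq 8r\kappa$. Hence the cells $(Z',j')$ of Lemma \ref{lemm:local} (2) satisfy \eqref{eq:budget} for $m'$. By Lemma \ref{lemm:depth} (1) the representations which occur on them have depth at least
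\begin{equation*}
3r(m+1) - 1 - (n-2) \geq 3rm'.
\end{equation*}
The sets $U(Z',j')$ are the fibers of the map $s \mapsto s|_{(2n+2)b}$ on $\mathcal S_n$. The locus in $\mathcal S_n$ where $\mathcal H^u\Psi$ has nonzero stalk is a union of these fibers, and its dimension is $\leq D - \max\{u,\kappa\}$. The induction hypothesis and the Leray spectral sequence give
\begin{equation*}
H^i_c(\mathcal S_n,\mathcal H^u\Psi) = 0 \quad \text{for } i > 2(D - \max\{u,\kappa\}) - m'.
\end{equation*}
By \eqref{eq:numerical} we conclude that $H^i_c(\mathcal S_n,\Psi) = 0$ for $i > 2D - \kappa - m' = 2D-m-1$.
\end{proof}

\section{Prime values}

In this section we prove Theorem \ref{theo:primes} and Theorem \ref{theo:hw}. We take $\ell = 2$ if $p$ is odd and $\ell = 3$ if $p = 2$. Degrees of places and divisors are measured over $\bF_q$. The positive constants $C_1,C_2,\ldots$ and $\delta$ depend only on $R$. All estimates are for $d$ larger than a bound which may depend on all of the data.

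\subsection{The counting function}
Put $r = \deg P$ and assume that $q > R+1$. We are free to enlarge $S$: at a new place we choose an integral $t_v$ for which $P(t_v)$ is a unit, and this affects neither \eqref{eq:reciprocity} nor the conclusion. If $r = 1$ we add a linear polynomial with a trivial extension $M_i$. So, replacing $R$ by $R+1$, we may assume that $r \geq 2$. We also enlarge $S$ so that there is a vector field $\partial$ on $C$ with no zeros or poles outside of $S$, and so that $S$ contains a place $\infty$ which splits completely in every $M_i$.

Let $\Gamma_i$ be the smooth projective curve with function field $k_i$. Let $\Gamma = \coprod \Gamma_i$, and let $a$ be the function equal to $a_i$ on $\Gamma_i$. Let $Y^\circ \to \Gamma^\circ$ be the \'etale cover defined by the $M_i$. Over $k = \overline{\bF}_q$ we choose a component $Y_c$ of $Y^\circ$ above each component $\Gamma_c$. This puts us in the setting of Section \ref{sect:families}.

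Fix a uniformizer $\varpi$ at $\infty$ and an effective divisor $H_0$ supported on $S$ which bounds the poles of the $t_v$. For $h \gg 0$ put $\mathcal L = \mathcal O(H_0 + h\infty)$ and $d = \deg \mathcal L$. We require that $(\lambda,\mu)$ be close to $(t_v,1)$ for $v \in S \setminus \{\infty\}$ and that $\varpi^h(\lambda,\mu)$ be close to $(t_\infty,1)$. With sufficient precision these conditions define a cell $(Z,j)$ over $\bF_q$, where $Z$ has support $S$ and is independent of $h$. Write $A = A(Z,j)$ and $U = U(Z,j)$. Every $N_c$ is at least $d - O(1)$, and $N_{\mathrm{tot}} = \sum N_c = rd + O(1)$.

Let $D_{s,i}$ be the divisor of roots of $s$ on $\Gamma_i$. It suffices to find an $s \in U(\bF_q)$ such that each $D_{s,i}$ is a single place with Frobenius conjugate to $\sigma_i$. Indeed, since $r \geq 2$ the sections $\lambda$ and $\mu$ have no common zero outside of $S$, so $t = \lambda/\mu$ has the required properties. Let $\mathcal N$ denote the number of such $s$.

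For a nonzero reduced divisor $D'$ let $c_e(D')$ be the coefficient of $T^e$ in $\prod_{w \in D'}(1-T^{\deg w})$. Then $-\sum_e e\,c_e(D')$ equals $\deg D'$ if $D'$ is a single place, and it is zero otherwise. For a tuple $\boldsymbol\rho = (\rho_i)$ of irreducible representations of the $G_i$ and a tuple $\mathbf e = (e_i)$ of non-negative integers put
\begin{equation*}
J(\boldsymbol\rho,\mathbf e) = \sum_{s \in U(\bF_q)} \prod_i \Big( c_{e_i}(D_{s,i}) \prod_{w \in D_{s,i}} \tr \rho_i(\Frob_w) \Big).
\end{equation*}
By orthogonality of characters, $\mathcal N$ is a positive multiple of
\begin{equation} \label{eq:total}
\sum_{\boldsymbol\rho} \prod_i \overline{\tr \rho_i(\sigma_i)} \sum_{\mathbf e} \prod_i (-e_i) \, J(\boldsymbol\rho,\mathbf e).
\end{equation}
Regard $\rho_i$ as a lisse sheaf on $\Gamma_i \cap \Gamma^\circ$. Up to sign, $J(\boldsymbol\rho,\mathbf e)$ is the sum of the Frobenius traces of the lisse sheaf $\mathcal F = \mathcal F_{\boldsymbol\rho,\mathbf e}$ on $U$ with stalks
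\begin{equation*}
\bigotimes_i \Big( \textstyle\bigwedge^{e_i} \overline{\bQ}_\ell[D_{s,i}(k)] \otimes \displaystyle\bigotimes_{\gamma \in D_{s,i}(k)} (\rho_i)_\gamma \Big).
\end{equation*}
This sheaf has finite monodromy, and over $k$ it is defined by a representation of $W_N$.

\subsection{Betti numbers}
The sign character requires care when $p = 2$, since the corresponding cover is then wildly ramified. We remove it by reducing modulo $\ell$.

\begin{lemm} \label{lemm:sign}
Over a field of characteristic $2$ or $3$, the sign character of $\mathfrak S_e$ is a composition factor of the permutation representation on the subsets of $\{1,\ldots,e\}$.
\end{lemm}

\begin{proof}
This is clear in characteristic $2$. In characteristic $3$, by restricting from $\mathfrak S_{e+1}$ we may assume that $e$ is even. Identify the permutation representation with the span of the squarefree monomials in $x_1,\ldots,x_e$, and put $[ij] = x_i - x_j$. Consider the span of the products $[\tau(1)\tau(2)] \cdots [\tau(e-1)\tau(e)]$ for $\tau \in \mathfrak S_e$. By the straightening law all linear relations among them follow from $[ij] = -[ji]$ and $[ij][kl] - [ik][jl] + [il][jk] = 0$. Sending the product to $\sgn(\tau)$ respects the first relation and takes the second to $\pm 3 = 0$.
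\end{proof}

\begin{prop} \label{prop:betti}
We have $\sum_i \dim H^i_c(U_k,\mathcal F) \leq C_1^d$.
\end{prop}

\begin{proof}
We work over $k$. By Poincar\'e duality we may bound ordinary cohomology instead, since the dual of $\mathcal F$ is a sheaf of the same form. The variety $U$ is the complement of a discriminant hypersurface in the affine space $A$. Let $U_i$ be its intersection with the $i$-dimensional member of a general flag of affine subspaces, and put $U_{-1} = \emptyset$. Let $\mathcal G$ be a lisse $\overline{\bF}_\ell$-sheaf on $U$. The direct image of $\mathcal G|_{U_i}[i]$ to $\bP^i$ is perverse, and its formation commutes with restriction to a general hyperplane. So by Artin vanishing $H^*(U_i,U_{i-1};\mathcal G)$ is concentrated in degree $i$. Thus
\begin{equation*}
\dim H^i(U,\mathcal G) \leq \beta_i(\mathcal G) := (-1)^i \left( \chi(U_i,\mathcal G) - \chi(U_{i-1},\mathcal G) \right),
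\end{equation*}
and $\beta_i$ is non-negative and additive in exact sequences.

Let $Y_s \subset Y^\circ$ be the zero set of $F_s$, and let $\widehat U \to U$ be the finite \'etale cover parametrizing triples of subsets of $Y_s$. Such a triple can record a lift of every root to $Y^\circ$, a set $I$ of roots, and a subset of $I$. The tensor product of the $(\rho_i)_\gamma$ is a summand of the permutation representation on lifts. The product of exterior powers is induced from a product of sign characters. So by Lemma \ref{lemm:sign} the composition factors of a reduction of $\mathcal F$ modulo $\ell$, counted with multiplicity, occur in the pushforward of $\overline{\bF}_\ell$ from $\widehat U$. Writing $\widehat U_i$ for the preimage of $U_i$, it is therefore enough to show that $|\chi_c(\widehat U_i)| \leq C_2^d$.

Regard $F_s = \mu^r P(\lambda/\mu)$ as a function on $C^\circ$. Let $H_1$ be the sum of $H_0 + h\infty$ and a sufficiently large fixed divisor with support $S$. Let $L_m$ and $L'_m$ be the spaces of functions on $C^\circ$ and on $Y^\circ$ with poles bounded by $mH_1$. Then $F_s$ and $\partial F_s$ lie in $L_{r+1}$, and the poles of $1/F_s$ along $S$ are bounded by $H_1$. Consider the equations
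\begin{equation*}
uF_s + v\,\partial F_s = 1, \qquad \epsilon_j^2 - \epsilon_j = u_j F_s \quad (j = 1,2,3)
\end{equation*}
in the unknowns $v \in L_{r+1}$, $u \in L_{2r+3}$, $\epsilon_j \in L'_{r+1}$, $u_j \in L'_{2r+3}$, and $s$ in the $i$th member of the flag. By Riemann--Roch the first equation is solvable exactly when $s \in U$, and in that case $L'_{r+1}$ surjects onto the functions on $Y_s$. The functions $u$ and $u_j$ are determined by the other unknowns. So the set of solutions is an affine bundle over $\widehat U_i$ and has the same Euler characteristic.

There are at most $C_3d$ equations in at most $C_3d$ variables, and their degree is $\leq r+1$. By a theorem of Adolphson and Sperber (\cite{AS88}; see also \cite{Kat01}), a subscheme of $\mathbb A^x$ defined by $y$ equations of degree $\leq z$ satisfies $|\chi_c| \leq 2^y \binom{x+y}{y}(z+1)^x$. This gives the required bound.
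\end{proof}

\subsection{Oscillating terms}

\begin{prop} \label{prop:oscillating}
Suppose that $\dim \rho_i > 1$ for some $i$ or that $e_i > d/(8r)$ for some $i$. Then $|J(\boldsymbol\rho,\mathbf e)| \leq C_1^d q^{\dim A - \delta d}$.
\end{prop}

\begin{proof}
We will find a direct summand $\mathcal F'$ of $\mathcal F$, defined over $\bF_q$, which has the same Frobenius traces at $\bF_q$-points and has depth $\geq d/(20r)$. Theorem \ref{theo:vanishing} then applies to $\mathcal F'$ with $m = \lfloor d/(200r^2) \rfloor$. The estimate follows from the trace formula, Deligne's bound on weights, and Proposition \ref{prop:betti}.

\textbf{Case 1:} every $\rho_i$ has dimension $1$. The representation defining $\mathcal F$ has a basis indexed by sets of letters, with $e_i$ letters on $\Gamma_i$. A basis vector is negated by the transposition of any two of its letters of the same type. There are at most $r$ types, so the depth is at least $(e_i - r)/2$. We take $\mathcal F' = \mathcal F$.

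\textbf{Case 2:} $\dim \rho_i > 1$. Decompose $\rho_i$ into isotypic parts on each geometric component $\Gamma_c$ of $\Gamma_i$. This decomposes each stalk of $\mathcal F$ according to the choice of an irreducible representation of $G_c$ at every root on $\Gamma_i$. Let $\boldsymbol\theta = (\theta_c)$ be a tuple of $1$-dimensional constituents, one for each component of $\Gamma_i$. Let $\mathcal F^{\boldsymbol\theta}$ be the summand of $\mathcal F_k$ given by the choices in which more than two thirds of the roots on each $\Gamma_c$ receive $\theta_c$. Let $\mathcal F'$ be the summand given by all of the remaining choices.

Frobenius preserves $\mathcal F'$ and permutes the $\mathcal F^{\boldsymbol\theta}$. If it fixed a tuple $\boldsymbol\theta$, then by irreducibility $G_c$ would act on $\rho_i$ by scalars. Since $G_i/G_c$ is cyclic, this would force $\dim \rho_i = 1$. Hence $\bigoplus \mathcal F^{\boldsymbol\theta}$ has trace zero at every $\bF_q$-point.

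For a choice contributing to $\mathcal F'$ there is a type $c$ on which no $1$-dimensional character occurs more than $2N_c/3$ times. Pairing off roots greedily, we find at least $N_c/6$ disjoint pairs as in Lemma \ref{lemm:criterion}. So $\mathcal F'$ has depth $\geq \min_c N_c/6$.
\end{proof}

\subsection{The main term}
Write $J(\mathbf e)$ for $J(\boldsymbol\rho,\mathbf e)$ when every $\rho_i$ is trivial. We evaluate these sums by a sieve, whose tail is controlled by the following lemma.

\begin{lemm} \label{lemm:tail}
The number of $s \in A(\bF_q)$ such that $F_s$ has at least $d/8$ distinct multiple zeros in $C^\circ(k)$ is at most $C_4^d q^{\dim A - d/(40r)}$.
\end{lemm}

\begin{proof}
Choose an effective divisor $\Delta$ on $C_k$ supported on $S$ of degree $N_{\mathrm{tot}} - \lfloor d/16 \rfloor$. For $s$ as in the statement, multiplication by $\partial F_s$ on $k[C^\circ]/(F_s)$ has rank $\leq N_{\mathrm{tot}} - d/8 < h^0(\Delta)$. So there is a nonzero $v \in H^0(\Delta)$ with $v\,\partial F_s = uF_s$, where $u$ lies in a fixed space of dimension $\leq C_5d$. Conversely any such $v$ vanishes at all simple zeros of $F_s$ in $C^\circ$, which forces $n_S(s) \geq \lfloor d/16 \rfloor$.

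By B\'ezout's theorem the components of $\{(s,u,v) \mid v\,\partial F_s = uF_s\}$ have total degree $\leq C_4^d$. Project those which are not contained in $\{v = 0\}$ to $A$. The closure of the image has total degree $\leq C_4^d$, and by Lemma \ref{lemm:codim} its codimension is at least $d/(32r) - O(1)$. An affine variety of dimension $\leq x$ and total degree $y$ has at most $yq^x$ points with coordinates in $\bF_q$, which finishes the proof.
\end{proof}

\begin{prop} \label{prop:main}
If $q$ is large in terms of $R$, then as $d \to \infty$ the quantity
\begin{equation*}
q^{-\dim A} \sum_{\mathbf e \,:\, e_i \leq d/(8r)} \prod_i (-e_i) \, J(\mathbf e)
\end{equation*}
tends to a positive limit.
\end{prop}

\begin{proof}
For $s \in A(\bF_q)$ and a place $v \notin S$ define
\begin{equation*}
\omega_v(s) = \begin{cases}
0 & \text{if } v(F_s) = 0, \\
-T_i^{\deg v} & \text{if } v(F_s) = 1 \text{ and the root over } v \text{ lies on } \Gamma_i, \\
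-1 & \text{if } v(F_s) \geq 2.
\end{cases}
\end{equation*}
For a finite set $Q$ of such places put $\omega_Q = \prod_{v \in Q} \omega_v$. Then $J(\mathbf e)$ is the coefficient of $T^{\mathbf e}$ in $\sum_s \prod_v (1+\omega_v(s)) = \sum_s \sum_Q \omega_Q(s)$.

We have $\sum e_i \leq d/8$. So a term with $\deg Q > d/4$ can contribute only if $s$ is as in Lemma \ref{lemm:tail}. Each $s$ gives at most $2^{N_{\mathrm{tot}}}$ nonzero terms, so for large $q$ these terms are negligible.

The function $\omega_v$ depends only on $s|_{2v}$. Thus for $\deg Q \leq d/4$ Riemann--Roch shows that the average of $\omega_Q$ over $A(\bF_q)$ is $\prod_{v \in Q} \overline\omega_v$, where $\overline\omega_v$ is the average over all values of $s|_{2v}$. Put $x = q^{-\deg v}$, let $\nu_i$ be the number of roots of $P_i$ in the residue field of $v$, and let $\nu = \sum \nu_i$. A direct count gives
\begin{equation*}
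\overline\omega_v = -x^2 - \nu x^2(1-x) - x(1-x)^2 \sum_i \nu_i T_i^{\deg v}.
\end{equation*}
Let $\zeta_i(u) = \prod_w (1-u^{\deg w})^{-1}$, the product being over the places of $k_i$ not above $S$. Comparing local factors we find that
\begin{equation*}
\Phi(T,z) := \prod_{v \notin S} \left(1 + z^{\deg v}\,\overline\omega_v \right) = \Phi_0(T,z) \prod_i \zeta_i(zT_i/q)^{-1},
\end{equation*}
where the Euler product $\Phi_0$ converges absolutely for $|z|,|T_i| \leq q^{1/10}$. By the Riemann hypothesis for curves, $\Phi$ is holomorphic on a polydisc of radius greater than $1$. So its Taylor coefficients decay exponentially, and the quantity in the statement tends to the value of $\prod_i (-\partial/\partial T_i)\Phi$ at $T_i = z = 1$.

Each $\zeta_i(T_i/q)^{-1}$ has a simple zero at $T_i = 1$ with negative derivative. Hence the limit is a positive multiple of $\Phi_0(1,1)$. This number is positive because at $T_i = 1$ we have $1 + \overline\omega_v = (1-x)(1+x-\nu x) > 0$.
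\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:primes}:]
The number of terms in \eqref{eq:total} and their coefficients grow polynomially in $d$. So if $q^\delta > C_1$ the terms covered by Proposition \ref{prop:oscillating} contribute $o(q^{\dim A})$. In the other terms every $\rho_i$ is a character of $G_i^{\mathrm{ab}}$. Apply Artin reciprocity to $\lambda - a_i\mu$. At the places above $S \setminus \{\infty\}$ its local symbols are those of $t_v - a_i$, and at the places above $\infty$ all symbols are trivial. By \eqref{eq:reciprocity} we get $\prod_{w \in D_{s,i}} \rho_i(\Frob_w) = \rho_i(\sigma_i)$ for every $s \in U(\bF_q)$. Thus \eqref{eq:total} equals
\begin{equation*}
\prod_i |G_i^{\mathrm{ab}}| \sum_{\mathbf e \,:\, e_i \leq d/(8r)} \prod_i (-e_i)\, J(\mathbf e) + o(q^{\dim A}).
\end{equation*}
By Proposition \ref{prop:main} this is positive for large $d$, and so $\mathcal N > 0$.
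\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hw}:]
Let $M_i$ be the Galois closure of $L_i/k_i$ and let $G_i' \subset G_i$ be the subgroup fixing $L_i$. By reciprocity the product of the symbols $\rec_w(b_i)$ over the places above $S$ is trivial. The symbols of norms from $L_i$ lie in the image of $G'_i$. Hence \eqref{eq:reciprocity} holds for some $\sigma_i \in G'_i$.

Enlarge $S$ to an admissible set. At each new place choose $t_v$ with very negative valuation divisible by every $|G_i|$. Since $M_i/k_i$ is unramified there, \eqref{eq:reciprocity} is unchanged, and $w(t_v-a_i) < 0$ for $w | v$. Now apply Theorem \ref{theo:primes}. As $\Frob_{w_i}$ is conjugate to an element of $G'_i$, the field $L_i$ has a place of degree $1$ over $w_i$.
\end{proof}

\section{Rational points on fibrations} \label{sect:fibration}

In this section we deduce Theorem \ref{theo:fibration} and Theorem \ref{theo:rational}. The groups $G_i^{\mathrm{ab}}$ may have order divisible by $p$, so we first check that Harari's formal lemma applies to the classes that we need. We write $\mathcal O_v$ and $\bF_v$ for the ring of integers and the residue field of $K_v$.

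\subsection{The formal lemma}

\begin{lemm} \label{lemm:chebotarev}
Let $\mathcal D$ be a smooth integral $\bF_q$-variety with a dominant morphism to $C$. Fix a connected finite \'etale Galois cover of $\mathcal D$ and a conjugacy class in its group. Then for infinitely many places $v$ the fiber $\mathcal D_v$ has an $\bF_v$-point whose Frobenius lies in this class.
\end{lemm}

\begin{proof}
The closed points with Frobenius in the given class have positive Dirichlet density by the Chebotarev density theorem. The closed points over finitely many places have density zero. So do those whose residue field is larger than that of their image in $C$, since there are $O(q^{e(\dim \mathcal D - 1/2)})$ of these in degree $e$.
\end{proof}

Let $X$ be a smooth projective variety over $K$, and let $\mathcal X$ be a smooth projective model over a dense open subset of $C$. We say that $\alpha \in \Br(K(X))$ is tame along a prime divisor if it is split by the fraction field of the strict henselization of the local ring. This holds if $\alpha$ has order prime to $p$ or is split by a finite separable extension of $K$. Over the henselization $\mathcal O$ a tame class can be written as
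\begin{equation} \label{eq:witt}
\alpha = \alpha_0 + (\psi,\varpi),
\end{equation}
where $\alpha_0 \in \Br(\mathcal O)$, $\varpi$ is a uniformizer, and the residue $\psi$ is an unramified character (\cite[Chapter XII]{Ser79}).

Let $\mathcal D \subset \mathcal X$ be the closure of the divisor. The identity \eqref{eq:witt} spreads out to an \'etale $\mathcal X$-scheme which maps isomorphically over a smooth dense open subset $\mathcal D^\circ \subset \mathcal D$. By Hensel's lemma and the vanishing of $\Br(\mathcal O_v)$ we obtain
\begin{equation} \label{eq:evaluation}
\inv_v \alpha(x) = \psi(\Frob_z)
\end{equation}
for every $x \in \mathcal X(\mathcal O_v)$ which meets $\mathcal D$ transversally at a point $z \in \mathcal D^\circ$. Note that such an $x$ exists through any $\bF_v$-point $z$ of $\mathcal D^\circ_v$, because a local equation of $\mathcal D$ does not lie in $\mathfrak m_z^2$.

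\begin{lemm} \label{lemm:formal}
Let $X^\circ \subset X$ be a dense open subset. Let $\mathcal B \subset \Br(X^\circ)$ be a finite group of classes which are tame along every prime divisor of $X$, and put $\mathcal B_0 = \mathcal B \cap \Br(X)$. Let $S$ be a finite set of places, and let $x_v \in X^\circ(K_v)$ for $v \in S$ satisfy $\sum_{v \in S} \inv_v \alpha(x_v) = 0$ for all $\alpha \in \mathcal B_0$. Then we can add finitely many places $v$ and points $x_v \in X^\circ(K_v)$ so that this equality holds for all $\alpha \in \mathcal B$.
\end{lemm}

\begin{proof}
For almost all $v$, evaluation at a point of $X^\circ(K_v)$ is a character of $\mathcal B/\mathcal B_0$. It suffices to show that the characters which occur for infinitely many $v$ generate the dual of $\mathcal B/\mathcal B_0$. Let $\alpha \in \mathcal B \setminus \mathcal B_0$. By purity (\cite{Ces19}) it has a nonzero residue along some divisor. By Lemma \ref{lemm:chebotarev} and \eqref{eq:evaluation} it takes a nonzero value at infinitely many places. So one of these characters is nonzero on $\alpha$.
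\end{proof}

\subsection{Proofs of the fibration theorems}

\begin{proof}[Proof of Theorem \ref{theo:fibration}:]
Choose a coordinate $t$ on $\bP^1$ so that no $m_i$ lies at infinity, and let $P_i$ be the monic polynomial defining $m_i$. Let $X^\circ$ be the complement of the fibers over infinity and the $m_i$. Let $\mathcal B \subset \Br(X^\circ)$ be generated by $B$ and the classes
\begin{equation*}
\phi^* \mathrm{Cores}_{k_i/K}(\psi, t-a_i), \qquad \psi \in \mathrm{Hom}(G_i,\bQ/\bZ).
\end{equation*}
This is a finite group of tame classes.

Let $(x_v) \in X(\mathbf A_K)^{\Br}$. Choose an admissible set $S$ containing the places at which we want to approximate. We take $S$ large enough that $\phi$ extends to $\mathcal X$ away from $S$ and the following conditions hold there.
\begin{enumerate}
\item The classes in $\mathcal B_0$ extend to $\mathcal X$. Those in $B$ extend to the preimage of the complement of the closures of the $m_i$.
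\item The fiber over any point of $\bP^1(\bF_v)$ outside of these closures has a smooth $\bF_v$-point.
\item Let $\mathcal X_i^\circ$ be a dense open subset of the closure of $X_i$ along which $\phi$ is smooth and on which \eqref{eq:evaluation} holds for all classes in $B$. If a place $w$ of $k_i$ splits completely in $M_i$, then the fiber of $\mathcal X_i^\circ$ over $w$ has a rational point whose Frobenius in $E_i$ is trivial.
\end{enumerate}
Conditions (2) and (3) follow from the Lang--Weil estimates. For (2) we use that the other fibers are split. For (3) we use that the cover of $\mathcal X_i^\circ$ defined by $E_i$ has a geometrically integral component over such a place $w$.

Next we impose the Hilbert condition as in \cite{Eke90}. Apply Lemma \ref{lemm:chebotarev} to a model of the cover defining $H$. For each conjugacy class we get a new place $v$ and a residue class in $\bF_v$, outside of the closures of the $m_i$, with that Frobenius. Any $t \in K$ with all of these reductions lies in $H$, because a subgroup meeting every conjugacy class is the whole group. Add these places to $S$, and use (2) to replace $x_v$ by a point above the chosen residue class. By (1) we still have $\sum_{v \in S} \inv_v \alpha(x_v) = 0$ for $\alpha \in \mathcal B_0$.

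Move the $x_v$ slightly so that they lie in $X^\circ$, and enlarge $S$ using Lemma \ref{lemm:formal}. After moving the points once more so that they lie in smooth fibers, we have
\begin{equation} \label{eq:orthogonal}
\sum_{v \in S} \inv_v \alpha(x_v) = 0 \quad \text{for all } \alpha \in \mathcal B.
\end{equation}
Applied to the corestrictions, this says that the $t_v = \phi(x_v)$ satisfy \eqref{eq:reciprocity} with $\sigma_i = 1$. Let $t$ be given by Theorem \ref{theo:primes}. If $t$ is close enough to the $t_v$, then $t \in H$ and $X_t$ is smooth. We now construct an adelic point $(x'_v)$ of $X_t$.

\textbf{Case 1:} $v \in S$. The implicit function theorem gives $x'_v \in X_t(K_v)$ close to $x_v$. The classes in $B$ take the same values at these two points.

\textbf{Case 2:} $v \notin S$ and the reduction of $t$ avoids the closures of the $m_i$. We obtain $x'_v$ from (2) and Hensel's lemma. The classes in $B$ vanish at $x'_v$ by (1).

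\textbf{Case 3:} $v \notin S$ and the reduction of $t$ lies on the closure of $m_i$. This reduction corresponds to the place $w_i$, which has degree $1$ over $v$ and splits completely in $M_i$. Lift a point $z$ as in (3) to $x'_v \in X_t(K_v)$. Since $w_i(t-a_i) = 1$, the lift meets $\mathcal X_i^\circ$ transversally. The classes in $B$ vanish at $x'_v$ by \eqref{eq:evaluation}.

By \eqref{eq:orthogonal} the point $(x'_v)$ is orthogonal to $B$.
\end{proof}

The last proof uses the specialization argument of \cite[Section 3.5]{Har94}.

\begin{proof}[Proof of Theorem \ref{theo:rational}:]
Let $\Pi$ be the Picard group of the generic fiber $X_\eta$ over a separable closure of $K(t)$. It is a lattice, on which the Galois group acts through a finite group $G$ of order prime to $p$. The prime-to-$p$ part of $H^3(K(t),\mathbb G_m)$ vanishes, by the Faddeev exact sequence and Tate's theorem that $H^2(L,\bQ/\bZ) = 0$ for global fields $L$. So there is a finite subgroup $B \subset \Br(X_\eta)$ of order prime to $p$ which surjects onto $H^1(G,\Pi)$.

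The smooth fibers have no nontrivial geometric cyclic \'etale covers of degree prime to $p$. Thus the residues of $B$ along them come from $\bP^1$. Using the Faddeev sequence again, we modify generators of $B$ by classes from $\Br(K(t))$ so that $B$ ramifies only along the singular fibers and the fiber over one rational point. By Remark \ref{rema:section} the group $B$ is then part of a splitting datum.

Over a dense open subset of $\bP^1$ the fibers are separably rational, and so they satisfy $H^1(\mathcal O) = H^2(\mathcal O) = 0$ by \cite{CR11}. Over this subset the relative Picard scheme is \'etale with proper components, so it is locally constant with fiber $\Pi$. Let $H$ be the Hilbert subset defined by the resulting $G$-cover. For $t \in H$ the group $\Br(X_t)/\Br(K)$ injects into $H^1(G,\Pi)$, compatibly with specialization. Hence $B$ surjects onto it, and an adelic point of $X_t$ orthogonal to $B$ lies in $X_t(\mathbf A_K)^{\Br}$.

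Now let $K_e$ be the constant extension of degree $e$. The subgroup of $G$ attached to $K_e$ depends only on $e_0 = \gcd(e,|G|)$. So over $K_e$ we may use the base change of the splitting datum constructed over $K_{e_0}$. Base change does not increase the degree of a datum, so these degrees are bounded by some $R$ independent of $e$. When $q^e \geq q_0(R)$, Theorem \ref{theo:fibration} approximates any point of $X(\mathbf A_{K_e})^{\Br}$ by a point in the Brauer--Manin set of a smooth fiber. By hypothesis the latter is a limit of rational points.
\end{proof}

\end{document}
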